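# Lie algebras of cohomological dimension one are free in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lie algebra of cohomological dimension one over a field of characteristic zero is free. This is the Stallings–Swan theorem for Lie algebras, and it answers a question of Bourbaki. It follows that a conilpotent cocommutative Hopf algebra in characteristic zero that is free as an algebra, or merely hereditary, is freely generated by primitive elements. No grading or finiteness is assumed.

## 1. Introduction

Stallings [St] and Swan [Sw] proved that a group of cohomological dimension one is free. Bourbaki [Bo, Ch. II, §2, footnote to Exercise 9] asked whether the same holds for Lie algebras. The following was known.

* The answer is yes for positively graded Lie algebras. In Hopf form, a connected graded cocommutative Hopf algebra in characteristic zero that is free as an algebra is the enveloping algebra of a free Lie algebra; see [Fo] and [FP, Theorem 7.2]. Foissy and Patras [FP] dualize this to identify graded commutative $B_\infty$-algebras with shuffle algebras.
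* The answer is yes for Lie algebras with two generators (Feldman [Fe]).
* The answer is no in characteristic $p>2$ (Mikhalev, Umirbaev and Zolotykh [MUZ]).

Characteristics $0$ and $2$ are recorded as open in [Zu] and, in July 2026, in [Ku].

**Theorem A.** *Let $L$ be a Lie algebra over a field of characteristic zero. If $H^2(L,M)=0$ for every $L$-module $M$, then $L$ is free.*

The Cartier–Milnor–Moore theorem then removes the grading from the Hopf structure theorem.

**Corollary B.** *For a conilpotent cocommutative Hopf algebra in characteristic zero, the following are equivalent: it is hereditary; it is a free associative algebra; it is freely generated by primitive elements. In particular, if $U(L)$ is a free associative algebra, then $L$ is a free Lie algebra.*

Section 9 shows that the example of [MUZ] also works in characteristic $2$. So Bourbaki's question has a positive answer exactly in characteristic zero.

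**Outline.** Suppose first that $L$ is finitely generated. Section 3 shows that every subalgebra avoiding a certain finite-dimensional subspace is free. This gives a free ideal of finite codimension. We then climb back to $L$ one dimension at a time. Each step is a control system on a free Lie algebra, and Sections 4–7 show that a controllable system defines a free Lie algebra. Section 8 assembles the proof and removes finite generation.

**Sources of ideas.** The bracket of Section 3 is related to the pseudobrackets of [BDK] and the double brackets of [VdB]. Sections 6 and 7 are inspired by Cauchy characteristics and differential flatness [FLMR]. The rank argument in Proposition 7.2 resembles the flat extension theorem of [CF]. Lemma 4.1 and Corollary 4.2 are essentially the rank and primitivity theorems of Mikhalev and Zolotykh [MZ], reproved in the form we need.

## 2. Preliminaries

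Until Section 9 the ground field $k$ has characteristic zero. Write $F(X)$ for the free Lie algebra on $X$ and $*$ for the free product. Write $U=U(L)$, with augmentation ideal $I=I_L$, counit $\varepsilon$, antipode $S$ and coproduct $\Delta u=u_1\otimes u_2$. Let $U_{(j)}$ be the PBW filtration. We use these standard facts.

1. $\operatorname{cd}L\le1$ if and only if $I$ is projective, if and only if $U$ is left and right hereditary. The property passes to subalgebras.
2. For a subalgebra $H$, the algebra $U$ is free over $U(H)$ on either side, and $U/UH$ is the symmetric coalgebra on $L/H$. Thus $UH\cap L=H$, and $H$ is finitely generated if the left ideal $UH$ is.
3. Subalgebras of free Lie algebras are free (Shirshov–Witt). Also $L*F(Y)=L\ltimes\mathfrak f$, where $\mathfrak f$ is the free Lie algebra on the free $U$-module with basis $Y$ (elimination).
4. Submodules of free modules over a free associative algebra are free [C2]. In particular such an algebra is coherent.
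5. $U$ embeds in a division ring [C1]. A projective module over a hereditary ring is a direct sum of finitely generated modules [Al].

A derivation $\xi:L\to M$ is the same thing as a module map $I\to M$. We extend it to $U$ by $\xi(1)=0$. Put
$$Z(L)=\operatorname{Der}(L,U)=\operatorname{Hom}_U(I,U).$$
This is a right $U$-module. The submodule of derivations vanishing on $H$ is written $Z(L)^H$. If $L=F(X)$, then $\partial_x$ sends $x$ to $1$ and the other generators to $0$.

**Lemma 2.1.** *(a) A left ideal $J\subset I$ that is a coideal equals $U(J\cap L)$.*

*(b) If $X\subset L$ is a basis of the left module $I$, then $L$ is free on $X$.*

*Proof.* (a) The coalgebra map $U/U(J\cap L)\to U/J$ is injective on primitive elements, hence injective.

(b) By fact 2, $X$ generates $L$. Since $U=k\oplus\bigoplus_xUx$, induction on length shows that the words in $X$ are linearly independent. ∎

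The next lemma adapts Quillen's argument for filtered rings [Q].

**Lemma 2.2.** *Every finitely generated projective $U$-module $P$ is stably free, and $P\ne IP$ if $P\neq0$. If $L$ is finitely generated and $\operatorname{cd}L\le1$, then $L$ is residually nilpotent.*

*Proof.* Let $\tilde U=\bigoplus_jU_{(j)}s^j$ be the Rees algebra, so that $\tilde U/s=\operatorname{Sym}L$. A finitely presented graded $\operatorname{Sym}L$-module is defined over finitely many variables. It is therefore a coherent $\tilde U$-module, and it has a finite graded resolution by free $\tilde U$-modules of finite rank.

Write $P=U^ne$ with $e$ idempotent, and put $M=\tilde U^ne\oplus\tilde U^n(1-e)$. Then $\tilde U^n\subset M\subset s^{-c}\tilde U^n$ for some $c$. Coherence passes to extensions and to finitely generated submodules, so $M/\tilde U^n$ is coherent. The factors of its finite $s$-adic filtration are then finitely presented over $\operatorname{Sym}L$. Hence $M$ has a resolution as above. So does its summand $\tilde U^ne$, because $\tilde U$ is connected graded. Inverting $s$ and taking degree zero shows that $P$ is stably free.

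If $P=IP$, then $P\oplus U^a\cong U^a$ for some $a$, and $P=0$ by fact 5.

For the last claim, $I$ is a finitely generated projective right module. Write $u=\sum x_i\phi_i(u)$ for $u\in I$, with $x_i\in I$ and $\phi_i:I\to U$ right linear. Since $\phi_i(I^{n+1})\subset I^n$, the ideal $J=\bigcap I^n$ satisfies $J=IJ$. It is a direct sum of finitely generated projective modules, so $J=0$. ∎

**Lemma 2.3.** *If $K\subset N*F(Y)$ is a subalgebra and $K_0=K\cap N$ is free, then $K$ is free.*

*Proof.* Filter $K$ by degree in $Y$, and let $G=K_0\oplus G_+$ be the associated graded algebra. It lies in $K_0\ltimes\mathfrak f$, which is free by facts 2 and 3. So $G$ and $G_+$ are free.

The graded $U(K_0)$-module $I_G/G_+I_G=I_{K_0}\oplus G_+/[G_+,G_+]$ is projective. Thus $G_+/[G_+,G_+]$ has a homogeneous $U(K_0)$-basis. Lift it to a homogeneous set $X\subset G_+$. A positively graded free Lie algebra is free on any homogeneous lift of a $k$-basis of its abelianization. Hence $G=K_0*F(X)$. Lifting $X$ to $K$ gives a filtered map $K_0*F(X)\to K$ that induces an isomorphism of associated graded algebras. ∎

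## 3. A bracket, and subalgebras avoiding a finite-dimensional subspace

Give $U\otimes U$ the diagonal left action. It is a free module on $1\otimes U$, and also on $U\otimes1$. For $\xi,\eta\in Z(L)$ put
$$\{\xi,\eta\}(u)=(\xi\otimes1)\Delta\eta(u)+(1\otimes\eta)\Delta\xi(u)-(\xi\otimes\eta)\Delta u.\tag{3.1}$$
Substituting $au$ for $u$, with $a\in L$ and $u\in I$, shows that this is a module map $I\to U\otimes U$. The last term vanishes on $L$.

Write a dot for the adjoint action of $U$ on $\mathfrak f\subset L*F(Y)$. For $p\in\mathfrak f$, let $\xi_p$ be the derivation of $L*F(Y)$ that kills $Y$ and sends $a\in L$ to $\xi(a)\cdot p$. Put $(u\otimes v)(p,q)=[u\cdot p,v\cdot q]$. Induction on the PBW degree of $u$ gives
$$\xi_p(u\cdot q)=[\xi(u_1)\cdot p,\;u_2\cdot q]+u\cdot\xi_p(q),\tag{3.2}$$
and therefore
$$[\xi_p,\eta_q]=\{\xi,\eta\}(p,q)+\eta_{\xi_p(q)}-\xi_{\eta_q(p)}.\tag{3.3}$$

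Define a submodule of $Z(L)$ by
$$\xi\diamond\eta=\{\lambda\circ\{\xi,\eta\}:\lambda\in\operatorname{Hom}_U(U\otimes U,U)\}.$$
It is symmetric in $\xi$ and $\eta$. For submodules, $\mathcal P\diamond\mathcal Q$ is the sum of the $\xi\diamond\eta$ with $\xi\in\mathcal P$ and $\eta\in\mathcal Q$. Call $\mathcal V$ **involutive** if $\mathcal V\diamond\mathcal V\subset\mathcal V$. Each $Z(L)^H$ is involutive.

**Proposition 3.1.** *Let $L$ be finitely generated with $\operatorname{cd}L\le1$. There is a finite-dimensional subspace $W\subset L$ such that every subalgebra $N$ with $N\cap W=0$ is free.*

*Proof.* Choose generators $x_1,\dots,x_n$ of $L$, and $\xi_i\in Z(L)$ with $u=\sum\xi_i(u)x_i$ for $u\in I$. Then
$$\{\xi_i,\xi_{i'}\}(u)=\sum_l\Delta(\xi_l(u))\,\{\xi_i,\xi_{i'}\}(x_l).\tag{3.4}$$
Let $m\geq0$ bound the total PBW degrees of the tensors $\{\xi_i,\xi_{i'}\}(x_l)$. Put $V_0=\sum kx_i$, $V_{i+1}=V_i+[V_i,V_i]$ and $W=V_m$.

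Let $N\cap W=0$. Put $R=U(N)$, $U_j=RU_{(j)}$ and $U_{-1}=0$. The ordered monomials in a basis of a complement to $N$ form a left $R$-basis of $U$, and those of length at most $j$ span $U_j$. Set
$$R_j=\{u\in R:\xi_i(u)\in U_j\text{ for all }i\},\qquad N_j=N\cap R_j.$$
The $N_j$ are subalgebras with union $N$.

*Step 1: $N_m=0$.* For $i\le m$ we claim that $U_jV_i\cap U_j\subset U_{j-1}V_{i+1}$. Choose the ordered basis so that it ends with a basis of $V_i$. Reordering the final factors that lie in $V_i$ writes any element of $U_jV_i$, modulo $U_{j-1}V_{i+1}$, as an $R$-combination of ordered monomials of length $j+1$. For an element of $U_j$ this combination vanishes, which proves the claim. An element of $N_m$ lies in $U_mV_0\cap U_0$. Applying the claim $m+1$ times shows that it is zero.

*Step 2: an identity.* Fix an ordered basis. Let $\lambda_w:U\to R$ take the coefficient of the monomial $w$. Call $\delta=\lambda_w\xi_i|_R\in Z(N)$ a *coefficient of order* $|w|$.

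Let $j>m$ and $u\in R_j$, and let $\delta=\lambda_w\xi_i$ and $\delta'=\lambda_{w'}\xi_{i'}$ have order at least $j$. On $U_j$ we have $\Delta\lambda_w=(1\otimes\lambda_w)\Delta=(\lambda_w\otimes1)\Delta$, and likewise for $w'$. Since $j+m<2j$, the map $\lambda_w\otimes\lambda_{w'}$ kills (3.4). By (3.1),
$$(\delta\otimes\delta')\Delta u=(\delta\otimes1)\Delta\delta'(u)+(1\otimes\delta')\Delta\delta(u).\tag{3.5}$$

*Step 3: nilpotence.* Fix $a\in N_j$, and let $\delta$ range over the coefficients of order at least $j$. Let $\Gamma$ be the finite-dimensional subcoalgebra generated by $1$ and the $\delta(a)$. For $u=a$ the left side of (3.5) is zero. It follows that $\delta(\Gamma)\subset\Gamma$, and that $\delta(\Gamma)=0$ if $\delta$ has order greater than $j$. So $\Gamma\subset R_j$, and (3.5) holds on $\Gamma$.

Let $\mathcal O=\Gamma^*$, a commutative local algebra with maximal ideal $\mathfrak m$, acting on itself by multiplication. Let $P,P'$ be the transposes of $\delta,\delta'$. Then (3.5) says
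$$P\circ\phi\circ P'=[P(\phi),P']\qquad(\phi\in\mathcal O).$$
Thus $Q=P\circ\phi$ satisfies $Q^2=[P(\phi),Q]$. So $\operatorname{tr}Q^r=0$ for $r\geq2$, and $Q$ is nilpotent. Hence $\mathfrak m+\sum_P\mathcal OP\mathcal O$ is an algebra of traceless operators, and is therefore nilpotent. Dually, $\Gamma$ has a finite filtration by subcoalgebras $0=\Gamma_0\subset\Gamma_1\subset\cdots$ with
$$\delta(\Gamma_r)\subset\Gamma_{r-1},\qquad\Delta c-1\otimes c\in\Gamma_r\otimes\Gamma_{r-1}\quad(c\in\Gamma_r).$$

Take a variable $y_\delta$ for each coefficient of order at least $j$, and consider the derivation $D=\sum\delta_{y_\delta}$ of $N*F(Y)$. The sum is finite on each element. By (3.2),
$$D(\Gamma_r\cdot Y)\subset[\Gamma_{r-1}\cdot Y,\;\Gamma_{r-1}\cdot Y].$$
The elements killed by a power of $D$ form a subalgebra. By induction it contains $\Gamma\cdot Y$, and hence it contains $a$.

*Step 4.* Thus $\exp D$ embeds $N_j$ in $N*F(Y)$, and the image meets $N$ in $N_{j-1}$. By Lemma 2.3 and induction, every $N_j$ is free. So $N$ is **locally free**, meaning that its finitely generated subalgebras are free.

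Only local freeness is used below. Freeness itself follows from the argument in §8.2, which assumes only local freeness and $\operatorname{cd}\le1$. ∎

## 4. Derivations of a free Lie algebra of finite rank

In this section $C$ is free of finite rank and $U=U(C)$. A subset **fills** $C$ if it lies in no proper free factor. Given positive weights on a basis, $\bar a$ denotes the top homogeneous part of $a$.

**Lemma 4.1.** *If a finite set $\Sigma$ fills $C$, there are a basis and positive real weights such that no nonzero element of $Z(C)$ kills all the $\bar a$, $a\in\Sigma$.*

*Proof.* Fix a large number $B$. Consider the bases $x_i$ and weights $w_i\geq1$ for which $\Sigma$ has degree at most $B$. Every $x_i$ occurs in $\Sigma$, so $w_i\le B$. Only monomials of length at most $B$ can occur. So the possible weight vectors form a finite union of compact polytopes, and we may maximize $\sum w_i$.

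The derivations killing all the $\bar a$ form a graded direct summand of $\bigoplus\partial_{x_i}U$, by fact 4. Suppose it is nonzero. Then it contains a homogeneous $\xi$ with $\xi(x_i)=1$ for some $i$. The derivation $\xi_y$ of $C*F(y)$ lowers the weighted degree in the $x$'s, so it is locally nilpotent.

Let $\psi:C\to C$ be $\exp\xi_y$ followed by $y\mapsto-x_i$. It preserves degrees, fixes each $\bar a$, kills $x_i$, and is the identity modulo the ideal generated by $x_i$. Thus $x_i$ and the $\psi(x_j)$, $j\ne i$, form a homogeneous basis in which no $\bar a$ involves $x_i$. We can now increase $w_i$ slightly, a contradiction. ∎

**Corollary 4.2.** *(a) Let $C'$ be a free factor of least rank containing a finite set $\Sigma$. A derivation into a free module that kills $\Sigma$ kills $C'$.*

*(b) Elements $a_1,\dots,a_r\in C$ that admit $\xi_i\in Z(C)$ with $\xi_i(a_j)=\delta_{ij}$ are part of a basis.*

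*(c) A subalgebra $H$ with $I/UH$ projective is a free factor.*

*Proof.* (a) Apply Lemma 4.1 in $C'$ to the top part of each component of the derivation.

(b) Take $\Sigma=\{a_j\}$ and compose the $\xi_i$ with a retraction $U\to U(C')$. The $a_j$ are then a basis of a direct summand of $I_{C'}$. By (a) the complement is zero. Apply Lemma 2.1(b).

(c) The left ideal $UH$ is a summand of $I$, so $H$ has finite rank. Apply (b) to a basis of $H$. ∎

**Lemma 4.3.** *Let $\Sigma_0,\dots,\Sigma_r\subset C$ be finite. Consider the solutions $(\xi,u^0,\dots,u^r)\in Z(C)\oplus U^{r+1}$ of*
$$\xi(a)=au^v\qquad(a\in\Sigma_v,\ 0\le v\le r).$$
*Their projection to $U^{r+1}$ is $Y\otimes U$ for a subspace $Y\subset k^{r+1}$.*

*Proof.* We may discard zero elements and empty sets. Passing to a free factor, we may assume that $\bigcup\Sigma_v$ fills $C$. Choose weights by Lemma 4.1.

First consider the equations for the top parts $\bar a$. Their solutions form a graded direct summand of a free module generated in degrees at most $0$. A solution is determined by the $u^v$, so there are none of negative degree. Hence the solutions are generated in degree $0$. Those of degree $0$ are maps $I\to I$, and under composition they form a unital subalgebra of $k^{r+1}$. This subalgebra has a basis of orthogonal idempotents $p_l$ with $\sum p_l=\mathrm{id}_I$. They correspond to the blocks of a partition of $\{0,\dots,r\}$.

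Now let $Y$ be the space of scalar vectors in the projection. Choose $J$ so that $Y\to k^J$ is bijective. It suffices to show that a solution with $u^v=0$ for $v\in J$ has all $u^v=0$. Otherwise $d=\max\deg u^v$ is positive. By Lemma 4.1, $\xi$ raises degrees by at most $d$. Its part of degree $d$ has the form
$$\bar\xi=\sum_lp_l(\cdot)\,S(w_l),$$
where $S(w_l)$ is the degree $d$ part of $u^v$ for $v$ in block $l$.

For $a\in\Sigma_v$, formula (3.1) gives $\{\xi,\xi\}(a)=\Delta(a)z^v$, where
$$z^v=u^v\otimes u^v+(\xi\otimes1+1\otimes\xi)\Delta u^v.$$
Let $\phi\in U^*$ vanish in degrees below $2d$. The map $\lambda(p\otimes q)=p_1\phi(S(p_2)q)$ is $U$-linear, so $(\lambda\{\xi,\xi\},(\lambda z^v)_v)$ is a solution. The $\lambda z^v$ are scalars, and they vanish for $v\in J$. Hence they all vanish.

So the map $p\otimes q\mapsto S(p)q$ kills the degree $2d$ part of each $z^v$. Since $S(u_1)\xi(u_2)=-\xi(Su)$, this reads
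$$w_jS(w_j)=\bar\xi(w_j)+S\bar\xi(w_j).$$
Multiplication is injective on tensors of bidegree $(d,d)$, so
$$w_j\otimes w_j=\sum_l(p_lw_j\otimes w_l+w_l\otimes p_lw_j).$$
Applying $p_j\otimes p_j$ gives $p_jw_j=0$ for every $j$. Applying $p_l\otimes p_l$ then gives $p_lw_j=0$. So every $w_j$ is zero, a contradiction. ∎

### The coalgebra of an involutive submodule

Let $\Theta\subset Z(C)$ be finitely generated and involutive. It is a free module. Put $\Theta^*=\operatorname{Hom}_U(\Theta,U)$, a left module. For $x\in\Theta^*$ define $\bar\Delta x\in\Theta^*\otimes\Theta^*$ by
$$\langle\bar\Delta x,\xi\otimes\eta\rangle=(\xi\otimes1)\Delta\langle x,\eta\rangle+(1\otimes\eta)\Delta\langle x,\xi\rangle-\langle x,\{\xi,\eta\}\rangle.\tag{4.1}$$
The last term makes sense because $\{\xi,\eta\}\in\Theta\otimes_U(U\otimes U)$.

Let $\mathcal X_\Theta=k\mathbf 1\oplus\Theta^*$, with $\mathbf 1$ grouplike and $\Delta x=x\otimes\mathbf 1+\mathbf 1\otimes x+\bar\Delta x$. For $a\in C$, let $a\mathbf 1\in\Theta^*$ be evaluation at $a$.

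**Lemma 4.4.** *$\mathcal X_\Theta$ is a cocommutative $U$-module coalgebra.*

*Proof.* By (3.3), the $\xi_p$ with $\xi\in\Theta$ span a Lie algebra $\Theta\otimes_U\mathfrak f$ acting on $\mathfrak f$. View $x$ as the Chevalley–Eilenberg cochain $\xi_p\mapsto\langle x,\xi\rangle\cdot p$. By (3.2) and (3.3), $dx(\xi_p,\eta_q)$ is the right side of (4.1) evaluated at $(p,q)$. So that expression is $U\otimes U$-linear in $\xi\otimes\eta$, and it defines a symmetric tensor $\bar\Delta x=x'\otimes x''$ with $dx(X,X')=[x'(X),x''(X')]$.

The part of $\mathfrak f$ multilinear in $y_1,y_2,y_3$ is $U^{\otimes3}\otimes\mathrm{Lie}(3)$. The only linear relation among the three cyclic permutations of $[[y_1,y_2],y_3]$ is the Jacobi identity. Evaluating $ddx=0$ on $(\xi_{y_1},\eta_{y_2},\zeta_{y_3})$ therefore shows that $(\bar\Delta\otimes1)\bar\Delta x$ is cyclically invariant. Together with symmetry, this is coassociativity.

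Finally, (4.1) gives $\bar\Delta(a\mathbf 1)=0$ and $\bar\Delta(ax)=\Delta(a)\bar\Delta x+a\mathbf 1\otimes x+x\otimes a\mathbf 1$ for $a\in C$. ∎

**Proposition 4.5.** *Suppose that $\mathcal X_\Theta$ is pointed. It has finitely many grouplike elements $\mathbf 1,\mathbf 1+e_1,\dots,\mathbf 1+e_r$, and the following hold.*

*(a) The image of $(e_1,\dots,e_r):\Theta\to U^r$ is $Y\otimes U$ for a subspace $Y\subset k^r$.*

*(b) If $r=0$, there are a finite set $G$ and a free factor $C'$ of $\tilde C=C*F(G)$ such that restriction to $C$ maps $Z(\tilde C)^{C'}$ isomorphically onto $\Theta\otimes_UU(\tilde C)$.*

*Proof.* The irreducible components of $\mathcal X=\mathcal X_\Theta$ are submodules, and $\mathcal X$ is finitely generated. So there are finitely many. By Lemma 2.1(a), the orbit $Uv$ of a grouplike $v$ is $U/UH_v$ for a subalgebra $H_v$. We enlarge $C$ until $\mathcal X$ is the sum of these orbits.

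Choose a finite-dimensional subcoalgebra $\Gamma$ generating $\mathcal X$. Suppose that it is not contained in the sum of the orbits. Then, in the component of some $v$, there is $x\in\Gamma\setminus Uv$ of counit zero whose reduced coproduct lies in $Uv\otimes Uv$. That coproduct is a symmetric cobar $2$-cocycle of a symmetric coalgebra, hence a coboundary. So $x\in Uv+p$ with $\Delta p=p\otimes v+v\otimes p$.

Put $\tilde U=U(C*F(g))$ and
$$\tilde{\mathcal X}=(\tilde U\otimes_U\mathcal X)\big/\tilde U(g\otimes v-1\otimes p).$$
This is a pointed module coalgebra containing $\mathcal X$, with the same grouplikes. The kernel of its counit is $\tilde U\otimes_U\Theta^*$. The element $x$ now lies in the orbit of $v$.

After finitely many such steps we have $\tilde C=C*F(G)$ and $\tilde{\mathcal X}=\bigoplus_{v=0}^r\tilde U/\tilde UH_v$. Each $\tilde I/\tilde UH_v$ embeds in the free module $\tilde U\otimes_U\Theta^*$. By Corollary 4.2(c), each $H_v$ is a free factor.

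The kernel of the counit is the quotient of $\tilde I\oplus\bigoplus_{v\geq1}\tilde Ue_v$ by the relations $a+ae_v=0$ for $a\in H_v$, where $e_0=0$. Its dual $\Theta\otimes_U\tilde U$ is therefore the module of solutions of
$$\xi(a)=au^v\quad(a\in H_v),\qquad u^0=0,$$
with $u^v=-\langle e_v,\xi\rangle$. For $r=0$ this is (b). Lemma 4.3 and faithful flatness give (a). ∎

## 5. The Levi form

Let $N$ be free of at most countable rank, and put $R=U(N)$, $I=I_N$ and $Z=Z(N)$.

For a right module $M$ put $\mu(M)=\dim M/MI$. Call $M$ **torsionless** if the linear forms $M\to R$ separate its elements.

**Lemma 5.1.** *A torsionless module with $\mu(M)<\infty$ is free of finite rank.*

*Proof.* The image of any map $M\to R^q$ is free of rank at most $\mu(M)$. Choose a map whose image has maximal rank. Its kernel is a direct summand on which all linear forms vanish, so it is zero. ∎

Topologize $Z$ by the submodules $Z^K$, where $K$ runs over the finitely generated free factors of $N$. Each $Z/Z^K$ is free of finite rank. An open submodule $\mathcal D$ has **finite type** if $\mathcal D/Z^K$ is finitely generated for large $K$. The bracket (3.1) is continuous in each variable separately.

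Let $\mathcal D\supset Z^K$ be an open submodule. Since $\operatorname{Der}(K,X)=(Z/Z^K)\otimes_RX$, a derivation $N\to X$ has a class in $(Z/\mathcal D)\otimes_RX$. For $\xi,\eta\in\mathcal D$, let
$$\omega(\xi,\eta)\in(Z/\mathcal D)\otimes_R(R\otimes R)$$
be the class of $\{\xi,\eta\}$. We call $\omega$ the **Levi form** of $\mathcal D$. By (3.3), the class of $[\xi_p,\eta_q]$ is $\omega(\xi,\eta)(p,q)$. In particular,
$$\omega(\xi u,\eta v)=\omega(\xi,\eta)(u\otimes v).$$

Write $\xi\perp\eta$ if $\omega(\xi,\eta)=0$, or equivalently if $\xi\diamond\eta\subset\mathcal D$. Orthogonals $\mathcal P^\perp$ are taken inside $\mathcal D$. The target of $\omega$ is a free right module over either factor $R$. Hence **$\mathcal D/\mathcal P^\perp$ is always torsionless.**

**Lemma 5.2.** *Let $\alpha,\beta,\gamma\in\mathcal D$ be pairwise orthogonal. Then $\alpha\perp\beta\diamond\gamma$ if and only if $\beta\perp\gamma\diamond\alpha$.*

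*Proof.* Write $[\beta_{y_2},\gamma_{y_3}]=\sum_p(\zeta^p)_p$, where $p$ runs over an $R$-basis of $[R\cdot y_2,R\cdot y_3]\cong R\otimes R$. The sum converges, and the $\zeta^p$ generate a dense submodule of $\beta\diamond\gamma$. The class of $[\alpha_{y_1},[\beta_{y_2},\gamma_{y_3}]]$ is $\sum_p\omega(\alpha,\zeta^p)(y_1,p)$. It has the form
$$\kappa_1\otimes[y_1,[y_2,y_3]]\in\big((Z/\mathcal D)\otimes_RR^{\otimes3}\big)\otimes\mathrm{Lie}(3),$$
and $\kappa_1=0$ exactly when $\alpha\perp\beta\diamond\gamma$.

Define $\kappa_2$ and $\kappa_3$ cyclically. The three classes sum to zero. The only relation among the three monomials is that their sum is zero, so $\kappa_1=\kappa_2=\kappa_3$. ∎

Let $C$ be generated by a finite part of a basis of $N$, and put $E=Z(C)$. Extend the elements of $E$ by zero on the other generators. Then $Z/Z^C=E\otimes_{U(C)}R$.

**Lemma 5.3.** *If $Z^C\subset\mathcal D$ and $Z^C\diamond\mathcal D\subset\mathcal D$, then $\mathcal D/Z^C=D\otimes_{U(C)}R$ with $D=\mathcal D\cap E$. The Levi form of $\mathcal D$ is obtained from that of $D$ by extension of scalars.*

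*Proof.* Modulo $Z^C$, write $\xi\in\mathcal D$ as $\theta+\sum\theta_{x,w}\,xw$. Here the coefficients lie in $E$, $x$ is a generator outside $C$, and $w$ is a word. On $C$ we have $\{\partial_x,\xi\}=(\partial_x\otimes1)\Delta\xi$. For a word $u$,
$$(\partial_x\otimes1)\Delta u=\sum_{u=u'xu''}\Delta(u')(1\otimes u'').$$
Choose a nonzero $\theta_{x,w}$ with $w$ as long as possible. It is the coefficient of $1\otimes w$ in $\{\partial_x,\xi\}|_C$, so it lies in $\mathcal D$. Subtract its term and repeat. The last assertion follows from bilinearity. ∎

## 6. Systems and changes of state

A **system** is a Lie algebra with a finite presentation
$$L=\langle t,c_1,\dots,c_n,b_1,\dots,b_m\mid[t,c_i]=f_i(c,b)\rangle.\tag{6.1}$$
Put $\tau=\operatorname{ad}t$ and $b^{(j)}=\tau^jb$. Then $L=N\rtimes kt$, where $N$ is free on the $c_i$ and the $b_l^{(j)}$. We call $C=F(c)$ the **state algebra**. Put $C_j=F(c,b,\dots,b^{(j-1)})$, so that $C_0=C$. Each $C_j$ is the state algebra of another presentation of the form (6.1).

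On $Z=Z(N)$ define $\nabla\xi=\tau\xi-\xi\tau$. This operator is continuous, and $\nabla(\xi u)=(\nabla\xi)u+\xi\tau(u)$. If $\lambda:R\otimes R\to R$ is $R$-linear, then so is $\tau\lambda-\lambda\tau$. Hence
$$\nabla(\lambda\{\xi,\eta\})\equiv\lambda\{\nabla\xi,\eta\}+\lambda\{\xi,\nabla\eta\}\pmod{\xi\diamond\eta}.\tag{6.2}$$

For open submodules $\mathcal V\subset\mathcal B$, define the open submodules
$$\mathcal V^+=\mathcal V+\nabla\mathcal V,\qquad(\mathcal V:\mathcal B)=\{v\in\mathcal V:\nabla v\in\mathcal B\},\qquad\mathcal V^-=(\mathcal V:\mathcal V).$$
The operator $\nabla$ induces an $R$-linear isomorphism $\mathcal V/\mathcal V^-\cong\mathcal V^+/\mathcal V$. So $\mathcal V^+$ has finite type if $\mathcal V$ has. Also $(Z^{C_{j+1}})^+=Z^{C_j}$. For involutive $\mathcal V$, (6.2) gives two facts:

* $\mathcal V^-\diamond\mathcal V^+\subset\mathcal V^+$;
* $(\mathcal V:\mathcal B)$ is involutive whenever $\mathcal V\diamond\mathcal B\subset\mathcal B$.

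The system is **controllable** if the only $\nabla$-stable open submodule is $Z$.

### Stabilization

A **stabilization** of $L$ is $\tilde L=L*F(G)$, with $G$ finite, together with any presentation (6.1) that has the same $t$ and has $\tilde N=N*F(\tau^jG:j\geq0)$ as its ideal.

For an open submodule $\mathcal D\subset Z$, let $\tilde{\mathcal D}$ be the kernel of $\tilde Z\to(Z/\mathcal D)\otimes_R\tilde R$. Embed $Z$ in $\tilde Z$ by extension by zero, and put $T=\tilde Z^N$. Then $\tilde{\mathcal D}$ is the closure of $T+\mathcal D\tilde R$. The embedding commutes with $\nabla$ and with the bracket. Moreover $\nabla T\subset T$, $T\diamond T\subset T$, and $\theta\diamond\xi\subset T$ for $\theta\in T$ and $\xi\in Z$.

It follows that the Levi form of $\tilde{\mathcal D}$ is the scalar extension of that of $\mathcal D$. Since $\tilde R$ is free over $R$, the operation $\mathcal D\mapsto\tilde{\mathcal D}$ preserves sums, finite type, involutivity, open orthogonals and the operation ${}^+$. It also preserves inclusions $\mathcal P\diamond\mathcal Q\subset\mathcal D$ for open $\mathcal P,\mathcal Q\subset\mathcal D$.

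**Proposition 6.1 (change of state).** *Suppose that $\mathcal V=(Z^C)^+$ is involutive. Let $\mathcal V\subset\mathcal B'\subset\mathcal B\subset\mathcal B'+\nabla\mathcal V$ be submodules with*
$$\mathcal V\diamond\mathcal B'\subset\mathcal B',\qquad\mathcal V\diamond\mathcal B\subset\mathcal B.$$
*Suppose that $\mathcal A=(\mathcal V:\mathcal B)$ and $\mathcal A'=(\mathcal V:\mathcal B')$ have finite type. Then some stabilization has a state algebra $C'$ with*
$$\tilde Z^{C'}\subset\tilde{\mathcal V}\subset(\tilde Z^{C'})^+,\qquad(\tilde Z^{C'})^++\tilde{\mathcal B}'=\tilde{\mathcal B}.$$

*Proof.* The modules $\mathcal A'\subset\mathcal A$ are involutive and contain $Z^C$. The operator $\nabla$ induces $\mathcal A/\mathcal A'\cong\mathcal B/\mathcal B'$. By Lemma 5.3, they correspond to finitely generated involutive submodules $\Theta'\subset\Theta\subset Z(C)$.

*Step 1: there is a finitely generated involutive $\Theta^0\subset\Theta$ such that $\mathcal X_{\Theta^0}$ is connected and $\Theta^0+\Theta'=\Theta$.*

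Extend scalars to $\bar k$, so that cocommutative coalgebras are pointed. Let $\mathbf 1+e_1,\dots,\mathbf 1+e_r$ be the nontrivial grouplikes of $\mathcal X_\Theta$, and put $\Theta^0=\bigcap\ker e_i$. This submodule is Galois stable, so it is defined over $k$. It is involutive by (4.1), since $\bar\Delta e_i=e_i\otimes e_i$. It is a direct summand of $\Theta$. So $\mathcal X_{\Theta^0}$ is a quotient of $\mathcal X_\Theta$ in which all grouplikes are identified, and it is connected.

It remains to show that $(e_i):\Theta'\to U(C)^r$ is onto. Each $\mathbf 1+e_i$ restricts to a grouplike of $\mathcal X_{\Theta'}$. By Proposition 4.5(a), it suffices to prove surjectivity modulo $I_C$.

Let $\varepsilon_i:\mathcal X_\Theta\to k$ be the counit on the component of $\mathbf 1+e_i$ and zero on the other components. It is a module map and a convolution idempotent. Choose $w\in\Theta$ with $\varepsilon\langle x,w\rangle=-\varepsilon_i(x)$ for all $x\in\Theta^*$. Then $\varepsilon\langle e_j,w\rangle=-\delta_{ij}$. Also $w(I)\subset I$, since $\varepsilon_i$ kills the orbit of $\mathbf 1$. It is enough to show that $w\in\mathcal A'+\mathcal AI$. Equivalently, we show that $\nu=\nabla w$ vanishes in
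$$Q=\mathcal B/(\mathcal B'+\mathcal BI).$$

For any $\xi\in Z$ we have $(1\otimes\varepsilon)\{\xi,w\}=\xi\circ w$. So the $R$-linear map $\xi\mapsto\xi\circ w$ preserves $\mathcal B$ and $\mathcal B'$, and it induces an operator $\Lambda$ on $Q$.

Applying $\varepsilon\otimes\varepsilon$ to (4.1) gives $\varepsilon\langle x,w\circ w\rangle=-\varepsilon_i(x)$. Thus $w\circ w-w\in\Theta I_C$. For $\theta\in\Theta$ and $u\in I_C$ we have $\xi\circ(\theta u)=\theta\,\xi(u)\in\mathcal B'$ and $\nabla(\theta u)\in\mathcal BI+\mathcal B'$. Hence $\Lambda^2=\Lambda$, and in $Q$
$$\nu=\nabla(w\circ w)=\nu\circ w+w\circ\nu.$$
Since $\nu(I)\subset I$, we have
$$\nu\circ w-w\circ\nu=(1\otimes\varepsilon-\varepsilon\otimes1)\{\nu,w\}.$$
This lies in $\mathcal BI+Z^C$, because $\nu\diamond w\subset\mathcal B$ and $1\otimes\varepsilon-\varepsilon\otimes1$ takes values in $I$. So $\nu=2\Lambda\nu$ in $Q$. As $\Lambda$ is idempotent, $\nu=0$ in $Q$.

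*Step 2: the new state algebra.* Apply Proposition 4.5(b) to $\Theta^0$, obtaining $\tilde C=C*F(G)=C'*F(x)$ with $x$ a finite tuple. Present $\tilde L=L*F(G)$ with state algebra $\tilde C$, adding $\tau G$ to the generators $b$. Then $T\subset(\tilde Z^{\tilde C})^+$, so $(\tilde Z^{\tilde C})^+=\tilde{\mathcal V}$.

Let $\mathcal A^0=Z^C+\Theta^0R$. By construction, $\tilde Z^{C'}+T=\tilde{\mathcal A}^0$. Hence
$$\tilde Z^{C'}\subset\tilde{\mathcal V}\subset(\tilde Z^{C'})^+=(\tilde{\mathcal A}^0)^+.$$
Step 1 gives $(\mathcal A^0)^++\mathcal B'=\mathcal B$, as required.

*Step 3: the new presentation.* Let $A=\tilde C*F(b,\tau G)$, and let $c'$ be a basis of $C'$. Write the relations of $\tilde L$ as $[t,c']=f'$ and $[t,x]=f''$, with $f',f''$ in $A$.

For $v\in\tilde Z^{\tilde C}$ we have $\nabla v=-v\tau$ on $\tilde C$. Since $\tilde Z^{C'}\subset(\tilde Z^{\tilde C})^+$, there are derivations $v_i$ that kill $\tilde C$ and $f'$ and satisfy $v_i(f''_j)=\delta_{ij}$. Let $A'$ be a free factor of $A$ of least rank containing $\tilde C$ and $f'$. By Corollary 4.2(a), the $v_i$ kill $A'$. Compose them with a retraction $\tilde R\to U(A)$. Corollary 4.2(b) then gives $A=A'*F(f'')*F(b')$, and shows that $c'$ is part of a basis of $A'$.

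Use the relations $[t,x]=f''$ to eliminate the generators $f''$. What remains is a presentation (6.1) with state algebra $C'$. ∎

## 7. Controllable systems are free

Fix a system (6.1). Call a submodule **reachable** if it is the last term of a finite chain of involutive submodules
$$Z^{C_j}=\mathcal V_0\subset\mathcal V_1\subset\cdots\subset\mathcal V_s,$$
for some $j$, in which $\mathcal V_{i+1}\subset\mathcal V_i^+$ and $\mathcal V_i^+/\mathcal V_{i+1}$ is free.

**Lemma 7.1.** *Let $\mathcal V$ be reachable.*

*(a) $\mathcal V$ has finite type, and $\mu(\mathcal V^+/\mathcal V)\le m$.*

*(b) $\mathcal V=\mathcal U^+$ for some reachable $\mathcal U$.*

*(c) Some stabilization has a state algebra $C'$ with $(\tilde Z^{C'})^+=\tilde{\mathcal V}$.*

*Proof.* (a) The module $\mathcal V_0^+/\mathcal V_0$ is a quotient of $Z^{C_j}/Z^{C_{j+1}}\cong R^m$. At each step,
$$\mathcal V_i^+/\mathcal V_i\cong\mathcal V_{i+1}/\mathcal V_i\;\oplus\;\mathcal V_i^+/\mathcal V_{i+1}.$$
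The module $\mathcal V_{i+1}^+/\mathcal V_{i+1}$ contains the second summand, and $\nabla$ maps the first summand onto the quotient. Both claims follow by induction.

(b) Put $\mathcal U_0=Z^{C_{j+1}}$ and $\mathcal U_{i+1}=(\mathcal V_i:\mathcal V_{i+1})$. These are involutive. By induction, $\mathcal U_i\subset\mathcal U_{i+1}\subset\mathcal V_i=\mathcal U_i^+$. Moreover $\mathcal U_i^+/\mathcal U_{i+1}\cong\mathcal V_i^+/\mathcal V_{i+1}$ is free.

(c) Start from the state algebra $C_{j+1}$. Apply Proposition 6.1 successively with $\mathcal V=\mathcal B'=\mathcal V_i$ and $\mathcal B=\mathcal V_{i+1}$. The finite type hypotheses hold by coherence. ∎

Call a submodule $\mathcal W\supset Z^C$ a **limit** if each finite subset of $\mathcal W$ lies in a reachable $\mathcal V$ with $Z^C\subset\mathcal V\subset\mathcal W$. These $\mathcal V$ form a directed family. So a limit is involutive and satisfies $\mu(\mathcal W^+/\mathcal W)\le m$. The module $Z^C$ is a limit, and so is the union of any chain of limits.

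**Proposition 7.2.** *Let $\mathcal W$ be a limit. Let $\mathcal T$ be involutive, with $\mathcal W\subset\mathcal T\subset\mathcal W^+$ and $\mathcal W^+/\mathcal T$ torsionless. Then $\mathcal T$ is a limit.*

*Proof.* Let $X_0$ have finite type, with $Z^C\subset X_0\subset\mathcal T$. We find a reachable module between $X_0$ and $\mathcal T$.

If $X\supset Z^C$ has finite type, its Levi form factors through $X/Z^K$ for large $K$. So $X+X\diamond X$ has finite type. We can therefore choose submodules $X_0\subset X_1\subset\cdots\subset\mathcal T$ of finite type with
$$X_i\diamond X_i\subset X_{i+1},\qquad X_i\subset(X_{i+1}\cap\mathcal W)^+.$$
Choose a reachable $\mathcal V$, with $Z^C\subset\mathcal V\subset\mathcal W$, so large that $X_i\subset(X_{i+1}\cap\mathcal V)^+$ for $i\le2m+1$. For these $i$ put
$$Y_i=\mathcal V^-+X_i+\mathcal V^-\diamond X_i\subset\mathcal V^+\cap\mathcal T.$$
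We claim that, for $i\le2m$,
$$Y_i\diamond Y_i\subset Y_{i+1},\qquad Y_i\subset(Y_{i+1}\cap\mathcal V)^+.\tag{7.1}$$

For the first inclusion apply Lemma 5.2 three times.

* In $Y_i$, the triple $(\mathcal V^-,\mathcal V^-,X_i)$ gives $\mathcal V^-\diamond Y_i\subset Y_i$, because $\mathcal V^-$ is involutive. The same holds for $Y_{i+1}$.
* In $Y_{i+1}$, the triple $(\mathcal V^-,X_i,X_i)$ gives $X_i\diamond Y_i\subset Y_{i+1}$.
* In $Y_{i+1}$, the triple $(\mathcal V^-,X_i,Y_i)$ gives $Y_i\diamond Y_i\subset Y_{i+1}$.

For the second, the right side contains $X_i$. It also contains $(\mathcal V^-)^+$, which equals $\mathcal V$ by Lemma 7.1(b). Let $u\in\mathcal V^-$, and write $x\in X_i$ as $a_0+\nabla a$ with $a_0,a\in X_{i+1}\cap\mathcal V$. By (6.2), $\lambda\{u,x\}\equiv\nabla(\lambda\{u,a\})$ modulo $\mathcal V$. Since $u\diamond a\subset Y_{i+1}\cap\mathcal V$, this proves (7.1).

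Let $\bar Y_i$ be the common kernel of the linear forms on $\mathcal V^+$ that kill $Y_i$. Then $\bar Y_i\subset\mathcal T$, because $\mathcal W^+/\mathcal T$ is torsionless. Since $\mu(\mathcal V^+/\mathcal V^-)\le2m$, Lemma 5.1 shows that $\mathcal V^+/\bar Y_i$ is free of rank at most $2m$. Hence $\bar Y_i=\bar Y_{i+1}$ for some $i\le2m$. Call this module $\mathcal Y$.

By (7.1), the Levi form of $\mathcal Y$ vanishes on $Y_i\times Y_i$. Since $\mathcal Y$ is a summand of $\mathcal V^+$, a linear form on $\mathcal Y$ that kills $Y_i$ is zero. Apply this to each argument of the Levi form in turn. It follows that $\mathcal Y$ is involutive.

Put $\mathcal Y'=\mathcal Y\cap\mathcal V$. It is involutive and contains $\mathcal V^-$, and $\mathcal V/\mathcal Y'$ is free. With $\mathcal U$ as in Lemma 7.1(b), we have $\mathcal U\subset\mathcal Y'\subset\mathcal U^+=\mathcal V$. So $\mathcal Y'$ is reachable.

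The module $\mathcal V^+/\mathcal Y'^+\cong\mathcal V/\mathcal Y'$ is free, and $Y_i\subset\mathcal Y'^+$ by (7.1). Hence $\mathcal Y\subset\mathcal Y'^+$. Finally, $\mathcal Y'^+/\mathcal Y\subset\mathcal V^+/\mathcal Y$ is free. So $\mathcal Y$ is reachable. ∎

**Theorem 7.3.** *A controllable system is a free Lie algebra.*

*Proof.* *Step 1: a maximal limit.* By Zorn's lemma, choose a maximal limit $\mathcal W$. Put $\mathcal D=\mathcal W^+$. Using the Levi form of $\mathcal D$, put $\mathcal B=\mathcal W^\perp$ and $\mathcal T=\mathcal B^\perp$. Then $\mathcal W\subset\mathcal T\subset\mathcal B$.

Apply Lemma 5.2 in turn to the triples $(\mathcal W,\mathcal W,\mathcal B)$, $(\mathcal W,\mathcal T,\mathcal B)$ and $(\mathcal T,\mathcal T,\mathcal B)$. This gives
$$\mathcal W\diamond\mathcal B\subset\mathcal B,\qquad\mathcal T\diamond\mathcal B\subset\mathcal B,\qquad\mathcal T\diamond\mathcal T\subset\mathcal T.$$
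By Proposition 7.2, $\mathcal T$ is a limit. Therefore
$$\mathcal B^\perp=\mathcal W.\tag{7.2}$$
By Lemma 5.1, $\mathcal D/\mathcal W$ and $\mathcal D/\mathcal B$ are free of finite rank. We shall prove that $\mathcal D=Z$.

*Step 2: a change of state.* Since $\mathcal W/\mathcal W^-\cong\mathcal D/\mathcal W$ is finitely generated, there is a reachable $\mathcal V$ with $\mathcal V+\mathcal W^-=\mathcal W$. Then $\mathcal D=\mathcal W+\nabla\mathcal V$. The modules $(\mathcal V:\mathcal W)$ and $(\mathcal V:\mathcal B)$ have free quotient in $\mathcal V$, so they have finite type.

Apply Lemma 7.1(c), and then Proposition 6.1 with $\mathcal B'=\mathcal W$. Until the end of Step 4 we work in the resulting stabilization, drop the tildes, and write $C$ for its state algebra. We have
$$Z^C\subset\mathcal W,\qquad(Z^C)^++\mathcal W^-=\mathcal B.\tag{7.3}$$
It is still true that the only $\nabla$-stable submodule containing $\mathcal D$ is $Z$.

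Since $\nabla Z^C\subset\mathcal W^\perp$, formula (6.2) gives $Z^C\diamond\mathcal D\subset\mathcal D$. By Lemma 5.3, the modules $\mathcal W\subset\mathcal B\subset\mathcal D$ come from submodules $W\subset B\subset D$ of $E=Z(C)$. Put $P=D^\perp\subset W$. It corresponds to $\mathcal D^\perp$, which contains $\mathcal W^-$. By (7.3),
$$\nabla:Z^C\to(B/P)\otimes_{U(C)}R\quad\text{is onto.}\tag{7.4}$$
So $B/P$ is finitely generated, and it is torsionless. Choose $\theta_1,\dots,\theta_q\in B$ lifting a basis of $B/P$. Choose also $\delta_1,\dots,\delta_s\in D$ lifting a basis of $D/W$.

*Step 3: the system is affine modulo $P$.* Let $A=C*F(b)=C\ltimes\mathfrak f$, and put $f=\tau|_C\in\operatorname{Der}(C,A)=E\otimes_{U(C)}A$. Let $f_{[j]}$ be its part of degree $j$ in $b$. For $v\in Z^C$ we have $\nabla v|_C=-v\circ f$. So $\partial_{b_l}\circ f\in B\otimes U(A)$. Euler's identity
$$\sum_l(\partial_{b_l}\circ f)\cdot b_l=\sum_jjf_{[j]}$$
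shows that $f-f_{[0]}\in B\otimes\mathfrak f$. Write
$$f\equiv f_{[0]}+\sum_{l\le q}\theta_l\otimes\beta_l\pmod{P\otimes\mathfrak f}.$$
By (7.4), there are $v_i\in Z^C$ such that $(v_i(\beta_l))$ is the identity matrix. By Corollary 4.2(b), the $c_i$ and the $\beta_l$ are part of a basis of $A$. So we may assume that $\beta_l=b_l$.

*Step 4: leading terms.* Put $M=E/D$, so that $Z/\mathcal D=M\otimes_{U(C)}R$. For $\delta\in D$, write $\omega(\theta_l,\delta)=\sum z\otimes(1\otimes u)$ with $z\in M$, and put
$$\sigma_l(\delta)=\sum z\otimes u\in M\otimes_kU(C),\qquad\sigma_l(\delta)[x]=\sum z\,x\,u.$$
The map $\sigma=(\sigma_l)_l$ is right linear in the second factor. By (7.2), it is injective on $D/W$.

Apply (3.3) to $[\theta_\beta,\delta_y]$ in $C*F(b,y)$, for each term $\theta\otimes\beta$ of $f-f_{[0]}$. Terms with $\theta\in P$ contribute zero modulo $\mathcal D$. The term $f_{[0]}$ contributes to $\nabla\delta$ an element of $E$. So the class of $\nabla\delta$ in $Z/\mathcal D$ lies in $\sum_l\sigma_l(\delta)[b_l]+M$.

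Put $\delta_{i,0}=\delta_i$. Let $\delta_{i,j+1}$ agree with $\nabla\delta_{i,j}$ on $C$ and kill all the $b_l^{(h)}$. The submodule $\mathcal D+\sum\delta_{i,j}R$ is $\nabla$-stable, so it equals $Z$. By induction, $\delta_{i,j}(C)\subset U(C_j)$, and the class of $\delta_{i,j+1}$ lies in
$$\sum_l\sigma_l(\delta_i)\big[b_l^{(j)}\big]+M\otimes_{U(C)}U(C_j).\tag{7.5}$$
Indeed, for $j\geq1$, the terms of $\delta_{i,j+1}(c)$ that involve $b^{(j)}$ are obtained from $\delta_{i,j}(c)$ by the derivation $b^{(j-1)}\mapsto b^{(j)}$. This operation commutes with reduction modulo $D$.

Give $C$ weight zero. Give the $b^{(j)}$ positive weights growing so fast with $j$ that the displayed sum in (7.5) is the top part. Splitting words at their first letter outside $C$ gives
$$M\otimes_{U(C)}R=M\oplus\bigoplus_{l,j}M\otimes_kb_l^{(j)}R.$$
Since $\sigma$ is injective and $R$ is flat over $U(C)$, the top parts in (7.5) are right $R$-linearly independent. Every nonzero combination of the classes of the $\delta_{i,j+1}$ therefore has positive degree. But these classes generate $M\otimes_{U(C)}R$, whose part of degree zero is $M$. Hence $M=0$, that is, $\mathcal D=Z$. By faithful flatness this also holds in the original system.

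*Step 5: conclusion.* The Levi form of $Z$ is zero, so $\mathcal W=Z$ by (7.2). Since $Z$ has finite type, it is reachable. By Lemma 7.1(c), some stabilization
$$\tilde L=\langle t,c,b\mid[t,c]=f\rangle$$
satisfies $(\tilde Z^{F(c)})^+=\tilde Z$. So there are derivations $v_i$ that kill $c$ and for which $(v_i(f_j))$ is the identity matrix. By Corollary 4.2(b), $F(c,b)$ has a basis $(c,f,b')$. Eliminating $f$ gives $\tilde L=F(t,c,b')$. Its subalgebra $L$ is free. ∎

## 8. Proof of Theorem A

### 8.1. The finitely generated case

**Proposition 8.1.** *Let $L$ be finitely generated with $\operatorname{cd}L\le1$. If $L$ has a locally free ideal $N_0$ of codimension one, then $L$ is free.*

*Proof.* By Lemma 2.2, $I_L\oplus U(L)^r$ is free of finite rank for some $r$. Put $L'=L*F(t,z_1,\dots,z_r)$, and choose $t_0\in L\setminus N_0$. Let $N$ be the ideal generated by $N_0$, $t-t_0$ and the $z_i$. Then $L'=N\rtimes kt$. By facts 2 and 3, $N$ is the free product of $N_0$ and a free Lie algebra. So $N$ is locally free. Put $R=U(N)$ and $\tau=\operatorname{ad}t$.

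The $U(L')$-module $I_N\cong I_{L'}/U(L')t$ is free of finite rank, with $t$ acting as $\tau$. Let $e_l$ be a basis. Then the $\tau^ie_l$ form an $R$-basis of $I_N$. Let $J_j$ be the span of those with $i\le j$.

Choose $h$ so that the reduced coproducts of the $e_l$ lie in $J_h\otimes J_h$. Since $\tau$ is a coderivation, the reduced coproduct of $\tau^ie_l$ lies in $\sum_{p=0}^iJ_{h+p}\otimes J_{h+i-p}$. Hence $J_j$ is a coideal for $j\geq2h$.

By Lemma 2.1(a), $J_{2h}=RC$ and $J_{2h+1}=RA$ for subalgebras $C\subset A$ of $N$. They are finitely generated, hence free, and $\tau C\subset A$. The module $I_A/U(A)C$ embeds in $J_{2h+1}/J_{2h}$, so it is projective. By Corollary 4.2(c), $A=C*F(b)$.

The map $\tau$ induces isomorphisms $J_i/J_{i-1}\to J_{i+1}/J_i$. So a basis of $C$, together with the $\tau^jb$, is a basis of $I_N$. By Lemma 2.1(b), $L'$ is a system.

An open submodule of $Z(N)$ contains all derivations that vanish on some $J_i$. Up to sign, $\nabla$ sends the form dual to $\tau^{j+1}e_l$ to the form dual to $\tau^je_l$. So the system is controllable. By Theorem 7.3, $L'$ is free, and hence so is $L$. ∎

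Now let $L$ be any finitely generated Lie algebra with $\operatorname{cd}L\le1$. Take $W$ from Proposition 3.1. By Lemma 2.2, some term of the lower central series meets $W$ trivially, and so is locally free. Refine the series to a chain of ideals
$$L=N_0\supset N_1\supset\cdots\supset N_s$$
with one-dimensional quotients and with $N_s$ locally free.

Suppose that $N_{i+1}$ is locally free. A finitely generated subalgebra of $N_i$ either lies in $N_{i+1}$ or satisfies the hypothesis of Proposition 8.1. So $N_i$ is locally free. By descending induction, $L$ is free.

### 8.2. The general case

Let $\operatorname{cd}L\le1$. By §8.1, $L$ is locally free. Call a subalgebra $H$ **split** if $I/UH$ is projective.

**Claim.** *If $H$ is split and $a\in L$, there is a smallest split subalgebra $H'$ containing $H$ and $a$. The module $UH'/UH$ has a finite basis consisting of elements of $H'$.*

Let $J\subset I$ be the common kernel of the derivations $L\to U$ that kill $H$ and $a$. For two such derivations, $\{\xi,\eta\}$ kills $H$ and $a$. It takes values in a free module, so it kills $J$. By (3.1), $(\xi\otimes\eta)\Delta J=0$. Thus $J$ is a coideal, and $J=UH'$. Every split subalgebra containing $H$ and $a$ contains $H'$.

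The class of $a$ lies in a finitely generated summand $P$ of $I/UH$. The module $J/UH$ is an intersection of kernels of linear forms on $P$. Finite intersections of such kernels are summands. Descending chains of summands of $P$ terminate, by Lemma 2.2. So $J/UH$ is a finitely generated summand, and $H'$ is split.

Write $H'=\langle H,a_1,\dots,a_r\rangle$. For finitely generated $H_0\subset H$, put $K=\langle H_0,a_1,\dots,a_r\rangle$. The modules $UK/UH_0$ are quotients of $U^r$ whose direct limit is the finitely presented module $J/UH$. Hence $UK/UH_0\cong J/UH$ for large $H_0$. The $U(K)$-module $I_K/U(K)H_0$ embeds in this module, so it is projective. By Corollary 4.2(c), $K=H_0*F(X)$. Then $X$ is the required basis, which proves the claim.

We finish with Kaplansky's dévissage. Write $I$ as a direct sum of finitely generated modules. Each summand lies in a countable subsum that is a coideal: repeatedly add the summands needed to express the reduced coproducts of the generators. So $L$ is the union of a continuous well-ordered chain of split subalgebras $H_\beta$, starting at $0$, with each $UH_{\beta+1}/UH_\beta$ countably generated.

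Applying the claim countably many times gives a basis of each quotient that consists of elements of $L$. The union of these bases is a basis of $I$. By Lemma 2.1(b), $L$ is free. ∎

## 9. Positive characteristic

The following example is due to [MUZ] for $p>2$. The argument below also covers $p=2$.

**Proposition 9.1.** *Over any field of characteristic $p>0$, the Lie algebra*
$$L=\langle x,y,z\mid x+[y,z]+(\operatorname{ad}x)^pz=0\rangle$$
*is not free, although $U(L)$ is a free associative algebra. In particular $\operatorname{cd}L=1$.*

*Proof.* Put $y'=y+x^p$. In $U(L)$ the relation reads $x=-[y',z]$, so $U(L)=k\langle y',z\rangle$.

Suppose that $L$ is free. Then it has a basis $a,b$ with $a\equiv y$ and $b\equiv z$ modulo $[L,L]$. The automorphism $(y',z)\mapsto(a,b)$ of $U(L)$ induces the identity on $k[y',z]$. By the theorem of Czerniakiewicz and Makar-Limanov, $\operatorname{Aut}k\langle y',z\rangle\to\operatorname{Aut}k[y',z]$ is an isomorphism over every field; see [C2, Ch. 6]. Hence $y'=a\in L$, and so $x^p\in L$. Since $x\ne0$, this contradicts the PBW theorem. ∎
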